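\documentclass[12pt,twoside]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{innercustomthm}{Theorem}
\newenvironment{customtheorem}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\Gamma}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hW}{\widehat{W}}
\newcommand{\hGa}{\widehat{\Gamma}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ol}{\overline}
\newcommand{\co}{\colon\thinspace}
\DeclareMathOperator{\Aut}{Aut}
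\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Isomorphisms of profinite hyperbolic Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a one-ended hyperbolic Coxeter group is determined by its finite quotients,
both among all Coxeter groups and among all virtually compact special hyperbolic groups,
and that it has the same finite outer automorphism group as its profinite completion.
The proof moves a configuration of profinite walls into the discrete group, one stratum at
a time. It also extends the theorem of Ash and Herwig--Lascar from free groups to
hyperbolic groups whose quasiconvex subgroups are separable.
\bigskip

\noindent{\bf AMS Math Classification:} 20F55, 20E18, 20F67, 20E26.
\end{abstract}

\maketitle

\section{Introduction}
Let $(W,S)$ be a Coxeter system. We always assume that the rank $|S|$ is finite, so that $W$
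is a finitely generated linear group and embeds in its profinite completion $\hW$. Two
finitely generated groups have isomorphic completions exactly when they have the same finite
quotients. One says that $W$ is \emph{profinitely rigid} in a class of groups if every member
$G$ of the class with $\hG\cong\hW$ is isomorphic to $W$.

It is an open problem to determine which Coxeter groups are profinitely rigid among Coxeter
groups. Santos Rego and Schwer treated the groups of rank at most $3$ (cf.\ \cite{SS}).
Kropholler and Wilkes distinguished right-angled Coxeter groups from one another
(cf.\ \cite{KW}), and Corson, Hughes, M\"oller and Varghese distinguished them from all other
Coxeter groups (cf.\ \cite{CHMV}). The most general results we know of are due to Hughes,
M\"oller and Varghese (cf.\ \cite{HMV}). They prove rigidity for several further families, and
they show that a hyperbolic Coxeter group \emph{of FC type} shares its completion with only
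finitely many Coxeter groups. Here and below, hyperbolic means word hyperbolic.

There is a parallel line of work on lattices. It includes Fuchsian groups (cf.\ \cite{BCR},
\cite{BMRS}), the recent rigidity theorem of Xu for lattices in $\mathrm{PSL}_2(\C)$
(cf.\ \cite{Xu}), and a preprint of Hou on real hyperbolic lattices (cf.\ \cite{Hou}). These
results do not cover general hyperbolic Coxeter groups, most of which are not lattices in
Lie groups.

The difficulty is that isomorphisms of completions may be far from discrete. If $\Delta$ is the
orientation preserving subgroup of a hyperbolic triangle reflection group, then
$\Out(\Delta)$ is finite, whereas $\Out(\widehat\Delta)$ contains the absolute Galois group of
$\Q$ (cf.\ \cite{GJ}).

Boggi and Funar overcame the same difficulty for mapping class groups (cf.\ \cite{BF1}). The
procongruence curve complex carries a Galois action. They showed, however, that the
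procongruence pants graph, which records how the $0$-dimensional boundary strata of moduli
space are joined along the $1$-dimensional ones, has essentially only the automorphisms
coming from the completed group. They bring one stratum at a time into standard position by an
element of the completed group, assemble the resulting maps at each finite level, and lift
them to the discrete pants graph, where a theorem of Margalit applies. The given automorphism
is thereby exhibited as a limit of discrete ones. In the sequel \cite{BF2}, they deduce
rigidity statements for completions of the extended mapping class group.

Their result suggests looking for similar rigidity in Coxeter groups, and our proof resembles
theirs in outline. Finite subgroups are analogous to the
$0$-dimensional strata. Centralizers of reflections, and their intersections, are analogous
to the stabilizers of the other strata. A homomorphism from $W$ to a completion $\hG$ amounts
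to a finite configuration of strata, which one may think of as a profinite chamber. We correct
it one stratum at a time, without changing it at a prescribed finite level, until it lies in
$G$. A discrete rigidity theorem then finishes the argument. A single stratum is
controlled by complex analysis in \cite{BF1}, and here by the geometry of thin polygons.

Let us call a group \emph{special hyperbolic} if it is hyperbolic and has a finite index
subgroup which is the fundamental group of a compact special cube complex. By Agol's theorem,
every cocompactly cubulated hyperbolic group is of this kind (cf.\ \cite{Agol}). Our main
result is the following (cf.\ Theorem~\ref{main}):

\begin{customtheorem}{A}
Let $W$ be a one-ended hyperbolic Coxeter group, and let $G$ be either a Coxeter group or a
special hyperbolic group. Every isomorphism $\hW\to\hG$ is, up to an inner automorphism of
$\hG$, induced by an isomorphism $W\to G$. Moreover, $\Out(W)$ is finite and there is an exact
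sequence:
\[1\to\Inn(\hW)\to\Aut(\hW)\to\Out(W)\to 1.\]
\end{customtheorem}

This applies, for instance, to every cocompact reflection group in $\mathbb{H}^n$, for
$n\geq 2$. With no hypothesis on the number of ends, we prove that a hyperbolic Coxeter group
shares its completion with only finitely many Coxeter groups (cf.\ Theorem~\ref{genus}). This
removes the FC hypothesis from the result of \cite{HMV} quoted above.

\begin{remark}
Both hypotheses on $W$ are needed in Theorem~A. The completion of the infinite dihedral group,
or of any affine Coxeter group, has infinitely many outer automorphisms, which act on the
translations by scalars in $\widehat{\Z}^\times$. We do not determine the profinitely rigid
groups among the remaining Coxeter groups, and we do not prove rigidity among all finitely
generated residually finite groups.
\end{remark}

Theorem~A comes from a statement about subgroups, in which the Coxeter group need not be
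hyperbolic (cf.\ Theorem~\ref{conjugateinto}):

\begin{customtheorem}{B}
Let $G$ be a special hyperbolic group. Every subgroup of $\hG$ which is abstractly isomorphic
to a one-ended Coxeter group is conjugate to a subgroup of $G$.
\end{customtheorem}

The correction procedure itself makes no use of reflections, and gives a general approximation
theorem (cf.\ Theorem~\ref{approximation}):

\begin{customtheorem}{C}
Let $G$ be a hyperbolic group whose quasiconvex subgroups are separable. Consider a finite
system of conditions of the form $x_u^{-1}x_v\in X$ on unknowns $x_v$, where each $X$ is a coset
of a quasiconvex subgroup of $G$. Every solution in $\hG$ of the system obtained by replacing
each $X$ with its closure is a limit of solutions in $G$.
\end{customtheorem}

For free groups, this is the theorem of Ash \cite{Ash} and of Herwig and Lascar \cite{HL}
(cf.\ \cite{AD} for the equivalence of their formulations, and \cite{EG} for free products). When
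the conditions form a single cycle, it amounts to the separability of products of subgroups,
proved by Ribes and Zalesskii for free groups (cf.\ \cite{RZ}) and by Minasyan in the present
generality (cf.\ \cite{Mi1}). Minasyan's theorem is an ingredient of our proof. To our knowledge,
Theorem~C is new even for closed surface groups.

\tableofcontents

Section~\ref{definitions} fixes the terminology and lists the known results which we use.
Section~\ref{discrete} contains the two discrete rigidity statements needed at the end of the
proof. In Section~\ref{strata}, we stratify the profinite completion and describe the paths
which leave a stratum and return to it (cf.\ Proposition~\ref{detour}). This is what allows us to
move a configuration along one stratum, and Theorem~C is deduced from it in
Section~\ref{systems}. In Section~\ref{chambers}, we translate homomorphisms into
configurations and prove Theorem~B. Theorem~A is proved in Section~\ref{isomorphisms}.

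\section{Definitions}\label{definitions}

\subsection{}\label{completions}
We regard a finitely generated residually finite group $G$ as a subgroup of $\hG$ and write
$\ol{X}$ for the closure in $\hG$ of a subset $X$. By compactness, $\ol{XY}=\ol{X}\,\ol{Y}$. A
subset $X\subseteq G$ is \emph{separable} if $\ol{X}\cap G=X$. A \emph{level} is a normal
subgroup $N$ of finite index in $G$, and $x,y\in\hG$ are \emph{congruent modulo $N$} if
$x\ol{N}=y\ol{N}$. Isomorphisms between profinite groups are continuous.

If $\G$ is generated by a finite set $S$, we topologize $\Hom(\G,\hG)$ as a closed subset of
$\hG^S$. The closure of the $G$-conjugacy class of a homomorphism is then its $\hG$-conjugacy
class.

\subsection{}
Let $G$ be a hyperbolic group. We write $|g|$ for word length and $\Lambda H\subseteq\partial G$
for the limit set of a subgroup $H$, which is empty if and only if $H$ is finite. We use the
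following facts (cf.\ Chapter~III.$\G$ in \cite{BH} and \cite{GH} for the first two, and
\cite{GMRS} for the last two).
\begin{enumerate}
\item[(H1)] There are finitely many conjugacy classes of finite subgroups. Every infinite
subgroup contains an element $g$ of infinite order, and $\langle g\rangle$ has finite index in
the centralizer of $g$. If $G$ is torsion free, it has finite cohomological dimension.
\item[(H2)] A finitely generated subgroup is quasiconvex if and only if it is undistorted.
Centralizers of elements, and finite intersections of quasiconvex subgroups, are quasiconvex.
\item[(H3)] For $H$ and $K$ quasiconvex, $\Lambda(H\cap K)=\Lambda H\cap\Lambda K$. If $H$ is
infinite, it has finite index in the stabilizer of $\Lambda H$.
\item[(H4)] For $H$ quasiconvex, there is an $n$ such that the intersection of $n$ conjugates
$g_iHg_i^{-1}$ is finite whenever the cosets $g_iH$ are distinct.
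\end{enumerate}

By a \emph{quasiconvex coset} we mean a set $aHb=ab\,(b^{-1}Hb)$, with $a,b\in G$ and $H$ a
quasiconvex subgroup. Single elements are quasiconvex cosets. Theorem~1.1 in \cite{Mi1} can be
stated as follows:

\begin{theorem}[Minasyan]\label{minasyan}
If all quasiconvex subgroups of a hyperbolic group are separable, then so is every finite
product of quasiconvex cosets.
\end{theorem}

\subsection{}
A special hyperbolic group $G$ is residually finite and virtually torsion free, and it has the
following properties.
\begin{enumerate}
\item[(S1)] Its quasiconvex subgroups are separable and special hyperbolic (cf.\ \cite{HW1}).
\item[(S2)] It is good: $H^i(\hG,M)\to H^i(G,M)$ is bijective for all $i$ and all finite modules
$M$ (cf.\ \cite{MZ}).
\item[(S3)] For $a,b\in G$, the set $\{x\in\hG\mid xax^{-1}=b\}$ is the closure of
$\{g\in G\mid gag^{-1}=b\}$.
\end{enumerate}
Property (S3) combines the hereditary conjugacy separability of $G$ (cf.\ Theorem~1.1 in
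\cite{MZ}) with Corollary~12.3 in \cite{Mi2}. The quotient of $G$ by a finite normal subgroup is
again special hyperbolic, because a torsion free subgroup of finite index embeds in it.
Hyperbolic Coxeter groups are special hyperbolic (cf.\ \cite{NR} and \cite{HW2}).

\subsection{}
Our arguments use only one feature of Coxeter presentations.

\begin{definition}\label{coxetertype}
A finite presentation $\G=\langle S\mid R\rangle$ is \emph{of Coxeter type} if $S$ is a union of
subsets $S_1,\ldots,S_k$, each generating a finite solvable subgroup of $\G$, such that every
relator is a word in the elements of one of the $S_i$. A \emph{group of Coxeter type} is a group
equipped with such a presentation.
\end{definition}

For a Coxeter group, the $S_i$ are the singletons and the pairs which generate finite dihedral
groups. Graph products of finite solvable groups, and fundamental groups of triangles of finite
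solvable groups, are also of Coxeter type.

\section{Rigidity of discrete homomorphisms}\label{discrete}
The two results of this section play the role which Margalit's theorem has in \cite{BF1}. Both
are obtained by standard methods.

\subsection{Nondegenerate homomorphisms}
Let $\G$ be a group of Coxeter type. A homomorphism $f\co\G\to G$ is \emph{nondegenerate} if
$f(\langle T\rangle)$ is infinite for every subset $T\subseteq S$ such that $\langle T\rangle$ is
infinite.

\begin{theorem}\label{finiteness}
Let $\G$ be a one-ended group of Coxeter type and $G$ a hyperbolic group. The nondegenerate
homomorphisms $\G\to G$ form finitely many conjugacy classes.
\end{theorem}

\begin{proof}
We use the limiting construction of Bestvina and Paulin (cf.\ \cite{Be}, \cite{Pa}) and read
off a splitting from the generators, as Mihalik and Tschantz do for simplicial trees
(cf.\ \cite{MT}).

Suppose that $f_1,f_2,\ldots$ are nondegenerate and pairwise nonconjugate. Let $(X,d)$ be a
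Cayley graph of $G$, with $\delta$-thin triangles. After conjugating $f_n$, we may assume that
the function $x\mapsto\max_{s\in S}d(x,f_n(s)x)$ on $G$ attains its minimum $\lambda_n$ at $x=1$.
Then $\lambda_n\to\infty$. Fix a nonprincipal ultrafilter $\omega$. The $\omega$-limit of the
pointed spaces $(X,d/\lambda_n,1)$ is an $\R$-tree $\mathcal{T}$, on which $\G$ acts by
isometries without a global fixed point.

Finite groups acting on $\mathcal{T}$ have fixed points. Hence each $s\in S$ fixes a nonempty
closed subtree $\mathcal{T}_s$, and $\mathcal{T}_s\cap\mathcal{T}_t\neq\emptyset$ when $s$ and $t$
lie in the same $S_i$. By Helly's theorem for trees, there are $s_-,s_+\in S$ with disjoint
fixed subtrees. Let $\beta$ be the shortest arc joining these subtrees. The projection of each
$\mathcal{T}_s$ to $\beta$ is a point or a closed subarc, and in the second case it equals
$\mathcal{T}_s\cap\beta$. Choose a closed arc $I\subset\beta$ of positive length which contains no
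endpoint of these projections. We obtain a partition $S=S_-\amalg S_0\amalg S_+$, with
$s_\pm\in S_\pm$, according to whether the projection of $\mathcal{T}_s$ lies on one side of $I$,
contains $I$, or lies on the other side.

No $S_i$ meets both $S_-$ and $S_+$. Therefore every relator holds in one of the subgroups
$A_\pm:=\langle S_\pm\cup S_0\rangle$, and
\[\G=A_-\ast_C A_+,\qquad\text{where } C:=\langle S_0\rangle.\]
The group $C$ fixes $I$ pointwise and the elements $s_\pm$ do not, so $C\neq A_\pm$. Since $\G$
is one-ended, $C$ is infinite. The following lemma then contradicts nondegeneracy.

\begin{lemma}
The group $f_n(C)$ is finite for $\omega$-almost all $n$.
\end{lemma}

\begin{proof}
Let $(x_n)$ and $(y_n)$ be sequences of vertices representing the endpoints of $I$, and let
$s\in S_0$. The orbits of $x_n$ and $y_n$ under the finite group $\langle f_n(s)\rangle$ have
diameter $o(\lambda_n)$ along $\omega$. Their quasi-centers $x_n'$ and $y_n'$ are at distance
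$o(\lambda_n)$ from $x_n$ and $y_n$, and $f_n(s)$ moves them by an amount bounded in terms of
$\delta$ (cf.\ Lemma~III.$\G$.3.3 in \cite{BH}). Geodesics with nearby endpoints fellow travel, so
such a bound holds along all of $[x_n',y_n']$. For $\omega$-almost all $n$, the middle third of
$[x_n,y_n]$ lies within $2\delta$ of $[x'_n,y'_n]$. There is thus a constant $\kappa$ such that,
for $\omega$-almost all $n$, every vertex $z$ of this middle third satisfies
\[|z^{-1}f_n(s)z|\leq\kappa\qquad\text{for all } s\in S_0.\]

There are finitely many $S_0$-tuples of elements of length at most $\kappa$. Let $M$ bound the
orders of those of their centralizers which are finite. The number of vertices $z$ tends to
infinity along $\omega$, so more than $M$ of them give the same tuple
$(z^{-1}f_n(s)z)_{s\in S_0}$. If $z$ and $z'$ give the same tuple, then $z^{-1}z'$ centralizes it.
It follows that $f_n(C)$ has infinite centralizer and, by (H1), commutes with an element $g$ of
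infinite order. The centralizer of $g$ has a central cyclic subgroup of finite index, so its
torsion elements form a finite subgroup. This subgroup contains $f_n(S_0)$, and hence $f_n(C)$.
\end{proof}
\end{proof}

\subsection{Dense subgroups}
The next auxiliary fact combines two known theorems. For this use of Grothendieck's theorem,
see also \cite{JL}.

\begin{proposition}\label{pairs}
Let $u\co\G\to G$ be a homomorphism of special hyperbolic groups. If $\hat u\co\hGa\to\hG$ is an
isomorphism, then so is $u$.
\end{proposition}

\begin{proof}
The map $u$ is injective, since $\G$ is residually finite. Let $\G_0$ be a cocompactly cubulated
subgroup of finite index in $\G$, and put $G_0:=G\cap\hat u(\ol{\G_0})$. Then $\G_0\to G_0$ also
induces an isomorphism of completions.

By the main theorem of \cite{DFWZ}, every cocompactly cubulated hyperbolic group has a
projective Anosov representation. This gives $\rho\co\G_0\to\mathrm{SL}_m(\R)$ and constants
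$c,c'>0$ such that the logarithm of the ratio of the two largest singular values of
$\rho(\gamma)$ is at least $c|\gamma|-c'$.

By Th\'eor\`eme~1.2 in \cite{Gr}, a homomorphism of finitely generated groups which induces an
isomorphism of completions induces an equivalence between their categories of finite
dimensional representations over any field. Hence $\rho=\rho'\circ u$ for some
$\rho'\co G_0\to\mathrm{GL}_m(\R)$.

The function $\nu(g):=\log\|\rho'(g)\|+\log\|\rho'(g)^{-1}\|$ is subadditive, so it is bounded by
a multiple of the word length of $G_0$. On the other hand, $\nu(u(\gamma))\geq c|\gamma|-c'$ for
$\gamma\in\G_0$. Therefore $u(\G_0)$, and then $u(\G)$, is undistorted in $G$. By (H2) and (S1),
$u(\G)$ is separable. Since it is dense, it equals $G$.
\end{proof}

\section{Strata of the profinite completion}\label{strata}
In this section and the next, $G$ is a hyperbolic group whose quasiconvex subgroups are
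separable. In particular, $G$ is residually finite.

\subsection{Strata and their depth}\label{depth}
Fix quasiconvex subgroups $H_1,\ldots,H_r$ of $G$. Let $\cZ$ be the set of nonempty finite
intersections of $G$-translates of the limit sets $\Lambda H_i$. For $Z\in\cZ$, let $G_Z$ be its
stabilizer in $G$. By (H2) and (H3), the group $G_Z$ is quasiconvex and $\Lambda G_Z=Z$.

The \emph{depth} of $Z$ is the largest $d$ for which there is a chain
$Z=Z_1\supsetneq\dots\supsetneq Z_d$ in $\cZ$. It is finite. Indeed, by (H3) and (H4), there is
a uniform bound on the number of translates of the $\Lambda H_i$ which contain a given point.
Each $Z_j$ is the intersection of the translates which contain it, so their number increases
strictly along a chain. Depth is $G$-invariant and decreases under proper inclusion.

Choose a set $\cR$ of representatives for the $G$-orbits in $\cZ$.

\begin{definition}
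A \emph{stratum} of type $Z\in\cR$ is a left coset $y\,\ol{G_Z}\subseteq\hG$, considered together
with its type. Its depth is the depth of $Z$. We denote by $E_Z$ the subgroup of $\ol{G_Z}$
\emph{abstractly} generated by $G_Z$ and by the closures $\ol{G_Z\cap G_Y}$, for $Y\in\cZ$ with
$Y\subsetneq Z$.
\end{definition}

Thus $E_Z$ is the part of the stratum $\ol{G_Z}$ which is reached from $1$ by finitely many
discrete steps and steps along smaller strata. Note that $G_Z\cap G_Y$ is quasiconvex, with
limit set $Y$.

\subsection{Profinite polygons}
The following consequence of Theorem~\ref{minasyan} is proved as in the case of two subgroups
(cf.\ \cite{Mi3}).

\begin{lemma}\label{polygon}
Let $X_1,\ldots,X_m$ be quasiconvex cosets and let $p_i\in\ol{X_i}$ satisfy $p_1\cdots p_m=1$. For
every level $N$, there are $q_i\in X_i$, congruent to $p_i$ modulo $N$, such that
$q_1\cdots q_m=1$.
\end{lemma}

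\begin{proof}
Write $X_i$ as a left coset of a quasiconvex subgroup $K_i$. The set $X_i':=X_i\cap p_i\ol{N}$ is
a left coset of $K_i\cap N$, and its closure contains $p_i$, because $p_i\ol{N}$ is open. Hence
$1$ lies in the closure of $X_1'\cdots X_m'$. This product is separable by
Theorem~\ref{minasyan}, so it contains $1$.
\end{proof}

\subsection{Paths returning to a stratum}
The whole correction procedure rests on the next statement.

\begin{proposition}\label{detour}
Let $\Sigma$ be a stratum of type $Z$ and depth $d$. Let $y_0,\ldots,y_m\in\hG$ be such that
$y_0,y_m\in\Sigma$ and, for each $i=1,\ldots,m$, one of the following holds:
\begin{enumerate}
\item[(a)] $y_{i-1}^{-1}y_i\in G$;
\item[(b)] $y_{i-1}$ and $y_i$ lie in a common stratum, different from $\Sigma$, whose type $Z_i$
has depth at most $d$.
\end{enumerate}
Then $y_0^{-1}y_m\in E_Z$.
\end{proposition}

\begin{proof}
Put $H:=G_Z$. After a left translation, we have $y_0=1$ and $\Sigma=\ol{H}$. In case (a), put
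$X_i:=\{y_{i-1}^{-1}y_i\}$ and $K_i:=\{1\}$. In case (b), put $X_i=K_i:=G_{Z_i}$. We apply
Lemma~\ref{polygon} to the cosets $X_1,\ldots,X_m,H$. For every level $N$, it gives elements
$z_0=1,z_1,\ldots,z_m$ of $G$ such that $z_i$ is congruent to $y_i$ modulo $N$ and
\[z_{i-1}^{-1}z_i\in X_i,\qquad z_m\in H.\]
If we are in case (b) with $Z_i=Z$, then $y_i\notin\ol{H}$. From now on we take $N$ so small that
$z_i\notin H$ for all such $i$.

\begin{lemma}\label{bounded}
There is a set $P\subseteq H$, independent of $N$, which contains $z_m$ and is a finite union of
finite products whose factors are single elements of $H$ or subgroups $H\cap G_Y$, with
$Y\in\cZ$ and $Y\subsetneq Z$.
\end{lemma}

\begin{proof}
Put $B_i:=z_iK_i$. A geodesic $[z_{i-1},z_i]$ stays at bounded distance from $B_i$: in case (a)
it has fixed length, and in case (b) both its endpoints lie in $B_i$. Geodesic $(m+1)$-gons are
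uniformly thin, so a geodesic $[1,z_m]$ stays at bounded distance from $\bigcup_iB_i$. It also
stays at bounded distance from $H$. Hence there are a constant $D$, independent of $N$, and
elements $h_0=1,h_1,\ldots,h_\ell=z_m$ of $H$ such that $|h_{j-1}^{-1}h_j|\leq D$ and each $h_j$ is
within $D$ of some $B_i$.

We shorten this sequence. Starting from $j=0$, choose a set $B_i$ within $D$ of $h_j$, and jump to
the last term $h_{j'}$ which is within $D$ of this same $B_i$. If $j'<\ell$, move on to
$h_{j'+1}$ and repeat. No index $i$ is used twice. Therefore $z_m$ is a product of at most $m$
elements of $H$ of length at most $D$ and of at most $m$ \emph{jumps} $a^{-1}a'$, where
$a,a'\in H$ are within $D$ of the same $B_i$.

For such a jump, choose $c,c'\in G$ of length at most $D$ with $ac,a'c'\in B_i$. Then
\[a^{-1}a'\in H\cap cK_ic'^{-1},\]
and this set is a right coset in $H$ of the subgroup $L:=H\cap cK_ic^{-1}$. There are only
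finitely many triples $(i,c,c')$. So it suffices to show that $L$ is finite or is contained in
some $H\cap G_Y$ with $Y\subsetneq Z$.

In case (a), the group $L$ is trivial. In case (b), we have $L=G_Z\cap G_{cZ_i}$, whose limit set
is $Y:=Z\cap cZ_i$. If $Y$ is empty, $L$ is finite. Otherwise $Y\in\cZ$ and
$L\subseteq H\cap G_Y$, and it remains to exclude $Y=Z$. If $Z\subseteq cZ_i$, then $Z=cZ_i$,
because the depth of $Z_i$ is at most $d$. Since $Z,Z_i\in\cR$, this forces $Z_i=Z$ and $c\in H$.
But then $z_i\in B_i=acH=H$, contrary to the choice of $N$.
\end{proof}

As $N$ shrinks, $z_m$ converges to $y_m$, so $y_m\in\ol{P}$. The closure of each product in
Lemma~\ref{bounded} is the product of the closures of its factors. Hence $\ol{P}\subseteq E_Z$.
\end{proof}

\section{Approximation of profinite configurations}\label{systems}

\begin{definition}
A \emph{coset system} consists of a finite set $V$ of variables and a finite set of
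\emph{constraints} $(u,v,X)$, where $u,v\in V$ and $X=aHb$ is a quasiconvex coset. A
\emph{solution in $G$} is a family $x\in G^V$ with $x_u^{-1}x_v\in X$ for every constraint. A
\emph{solution in $\hG$} is a family $x\in\hG^V$ with $x_u^{-1}x_v\in\ol{X}$ for every constraint.
\end{definition}

\begin{theorem}\label{approximation}
Let $G$ be a hyperbolic group whose quasiconvex subgroups are separable. For every level $N$,
every solution in $\hG$ of a coset system is congruent modulo $N$ to a solution in $G$.
\end{theorem}

We form $\cZ$ from the subgroups which occur in the given system, and keep it fixed. A coset
system has \emph{depth at most $d$} if each subgroup $H$ occurring in it is finite, or has a
limit set which belongs to $\cZ$ and has depth at most $d$. The given system has finite depth.
We prove the theorem for all systems of depth at most $d$, by induction on $d$. Inductions of
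this kind on the height of quasiconvex subgroups are familiar from \cite{AGM}.

\subsection{Normal systems}
A constraint $(u,v,X)$ is \emph{constant} if $X$ is a single element, and \emph{of type $Z$} if
$X=G_Z$ with $Z\in\cR$. A system is \emph{normal} if each of its constraints is of one of these
two kinds.

\begin{lemma}\label{normal}
Let $x$ be a solution in $\hG$ of a system of depth at most $d$, and let $N$ be a level. There are
a normal system of depth at most $d$, a solution $x'$ of it in $\hG$ extending $x$, and a level
$N'\subseteq N$, with the following property. Every solution in $G$ of the new system which is
congruent to $x'$ modulo $N'$ restricts to a solution of the old system.
\end{lemma}

\begin{proof}
Consider a constraint $(u,v,aHb)$. If $H$ is finite, then $x_u^{-1}x_v$ is an element of $aHb$,
and we replace the constraint by the constant one with this value.

If $H$ is infinite, write $\Lambda H=gZ$ with $g\in G$ and $Z\in\cR$. By (H3), $H$ has finite index
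in $H^+:=gG_Zg^{-1}$. We replace the constraint by three constraints involving two new
variables $u'$ and $v'$:
\[x_u^{-1}x_{u'}=ag,\qquad x_v^{-1}x_{v'}=b^{-1}g,\qquad x_{u'}^{-1}x_{v'}\in G_Z.\]
Together they say that $a^{-1}x_u^{-1}x_vb^{-1}$ lies in $H^+$, so $x$ extends to a solution $x'$ in
$\hG$. Since $H$ is separable and of finite index in $H^+$, every sufficiently small level $N'$
satisfies $HN'\cap H^+=H$. If $y$ is a solution in $G$ congruent to $x'$ modulo $N'$, then
$a^{-1}y_u^{-1}y_vb^{-1}\in HN'\cap H^+=H$. We take $N'$ small enough for all the constraints.
\end{proof}

\subsection{Moving a solution along a stratum}
Let $x$ be a solution in $\hG$ of a normal system of depth at most $d$, where $d\geq 1$. A
constraint $(u,v,G_Z)$ \emph{lies in} the stratum $x_u\ol{G_Z}=x_v\ol{G_Z}$ of type $Z$. We call it
\emph{straight} if $x_u^{-1}x_v\in E_Z$.

\begin{lemma}\label{straighten}
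For every level $N$, the solution $x$ is congruent modulo $N$ to a solution in $\hG$ for which all
constraints whose type has depth $d$ are straight.
\end{lemma}

\begin{proof}
Suppose that some constraint of type $Z$, of depth $d$, is not straight. Let
$\Sigma=y\,\ol{G_Z}$ be the stratum in which it lies. Consider the graph with vertex set $V$ whose
edges are the constraints which do not lie in $\Sigma$, including all the constant ones. The
values of $x$ along a path of this graph satisfy the conditions (a) and (b) of
Proposition~\ref{detour}. Therefore
\begin{equation}\label{component}
x_v^{-1}x_w\in E_Z\quad\text{whenever $v$ and $w$ are in the same component and }x_v,x_w\in\Sigma.
\end{equation}

For each component $C$ which contains a variable with value in $\Sigma$, choose such a variable
$v_C$. Choose $g_C\in G_Z$ congruent to $y^{-1}x_{v_C}\in\ol{G_Z}$ modulo $N$, and put
\[\gamma_C:=y\,g_C\,x_{v_C}^{-1}\in\ol{N}.\]
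For the other components, put $\gamma_C:=1$. Define $x'_v:=\gamma_Cx_v$ for $v\in C$. Then $x'$ is
congruent to $x$ modulo $N$.

A constraint which does not lie in $\Sigma$ has both its variables in one component, so the
element $x_u^{-1}x_v$ is unchanged. If $w\in C$ and $x_w\in\Sigma$, then~\eqref{component} gives
\[x'_w=y\,g_C\,(x_{v_C}^{-1}x_w)\in yE_Z.\]
Hence the constraints which were lying in $\Sigma$ are satisfied by $x'$ and are now straight. So
$x'$ is a solution with fewer nonstraight constraints of depth $d$, and we conclude by repeating
the operation.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{approximation}}
Let $x$ be a solution in $\hG$ of a system of depth at most $d$, and let $N$ be a level. By
Lemma~\ref{normal}, we may assume that the system is normal.

If $d=0$, all constraints are constant. On each component of the graph of constraints, the
values of $x$ lie in one coset $yG$. We multiply them on the left by an element of $\ol{N}$ which
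takes $y$ into $G$, and obtain the required solution.

If $d\geq 1$, we may assume by Lemma~\ref{straighten} that each constraint $(u,v,G_Z)$, with $Z$ of
depth $d$, is straight. Write
\[x_u^{-1}x_v=e_1\cdots e_k,\]
where each $e_j$ lies in $G_Z$ or in some $\ol{G_Z\cap G_{Y_j}}$, with $Y_j\subsetneq Z$. We replace
the constraint by a chain of $k$ constraints from $u$ to $v$, passing through $k-1$ new variables.
The $j$-th one is the constant constraint $\{e_j\}$ in the first case, and is given by the
subgroup $G_Z\cap G_{Y_j}$ in the second.

The new system has depth at most $d-1$, and $x$ extends to a solution of it in $\hG$. By the
induction hypothesis, this solution is congruent modulo $N$ to a solution in $G$. All the cosets
occurring in the chain from $u$ to $v$ are contained in $G_Z$. Hence this solution restricts to a
solution of the original system. \qed

\section{Homomorphisms to the profinite completion}\label{chambers}
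In this section, $G$ is a special hyperbolic group. By (S1), Theorem~\ref{approximation} applies
to it.

\subsection{Finite subgroups}
For $a,b\in G$, put $T(a,b):=\{g\in G\mid gag^{-1}=b\}$. By (H2), this set is empty or a quasiconvex
coset.

\begin{lemma}\label{tuples}
Let $a_1,\ldots,a_k,b_1,\ldots,b_k\in G$. Every $x\in\hG$ such that $xa_ix^{-1}=b_i$ for all $i$ is a
limit of elements of $G$ with the same property.
\end{lemma}

\begin{proof}
By (S3), the pair $(1,x)$ is a solution in $\hG$ of the system with two variables $u,v$ and
constraints $(u,v,T(a_i,b_i))$. If $(y_u,y_v)$ is a solution in $G$ close to it, then
$y_u^{-1}y_v$ is as required.
\end{proof}

The next proposition is due to Boggi and Zalesskii, following earlier work of Minasyan and
Zalesskii on elements of prime order (cf.\ \cite{BZ}, \cite{MZ}). We include a short proof.

\begin{proposition}\label{solvable}
Every finite solvable subgroup $J$ of $\hG$ is conjugate to a subgroup of $G$.
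\end{proposition}

\begin{proof}
Suppose first that $J=\langle x\rangle$ has prime order $p$. Let $N$ be a torsion free level with
$x\notin\ol{N}$, and put $G_N:=G\cap J\ol{N}$. The completion $J\ol{N}$ of $G_N$ has torsion, hence
infinite cohomological dimension. By (S2) and (H1), $G_N$ has a nontrivial torsion element. Since
$N$ is torsion free of index $p$ in $G_N$, a power of this element is congruent to $x$ modulo $N$.
Thus $x$ is a limit of torsion elements of $G$. These form finitely many conjugacy classes, so
$x$ is conjugate to one of them.

In general, we use induction on $|J|$. Let $J_0$ be a normal subgroup of prime index in $J$. We may
assume that $J_0\subseteq G$. Let $M$ be the normalizer of $J_0$ in $G$. By Lemma~\ref{tuples},
applied to the elements of $J_0$, we have $J\subseteq\ol{M}$. The group $M$ contains the centralizer
of $J_0$ with finite index, so it is quasiconvex. By (S1), it is special hyperbolic and its finite
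index subgroups are separable in $G$, so that $\ol{M}=\widehat{M}$. Hence $M/J_0$ is a special
hyperbolic group with completion $\ol{M}/J_0$. By the first case, $J/J_0$ is conjugate into
$M/J_0$, and so $J$ is conjugate into $M$.
\end{proof}

\subsection{From homomorphisms to coset systems}
We can now approximate a profinite chamber by discrete ones.

\begin{theorem}\label{density}
For every group $\G$ of Coxeter type, $\Hom(\G,G)$ is dense in $\Hom(\G,\hG)$.
\end{theorem}

\begin{proof}
Let $\phi\co\G\to\hG$ be a homomorphism, $N$ a level, and $S_1,\ldots,S_k$ as in
Definition~\ref{coxetertype}. By Proposition~\ref{solvable}, there are $x_i\in\hG$ such that
\[a_{i,s}:=x_i^{-1}\phi(s)x_i\in G\qquad\text{for all } s\in S_i.\]
For $s\in S_i\cap S_j$, the element $x_i^{-1}x_j$ conjugates $a_{j,s}$ to $a_{i,s}$. By (S3), it lies
in the closure of $T(a_{j,s},a_{i,s})$, which is therefore nonempty. So $(x_i)$ is a solution in
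$\hG$ of the coset system with constraints $(i,j,T(a_{j,s},a_{i,s}))$.

By Theorem~\ref{approximation}, there is a solution $(y_i)$ in $G$ congruent to $(x_i)$ modulo $N$.
For $s\in S_i$, put $\psi(s):=y_ia_{i,s}y_i^{-1}$. The constraints say precisely that this does not
depend on the choice of $i$. On each $S_i$, the map $\psi$ is conjugate to $\phi$, so it satisfies
all the relators. It thus defines a homomorphism $\G\to G$ congruent to $\phi$ modulo $N$.
\end{proof}

Theorem~B is a special case of the following:

\begin{theorem}\label{conjugateinto}
Let $\G$ be a group of Coxeter type which is finite or one-ended. Every injective homomorphism
$\phi\co\G\to\hG$ is conjugate to a homomorphism with image in $G$.
\end{theorem}

\begin{proof}
By (H1), the orders of the finite subgroups of $G$ are bounded by some $M$. For each
$T\subseteq S$ which generates an infinite subgroup, choose $M+1$ distinct elements of
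$\langle T\rangle$. The homomorphisms which are injective on each of these finite sets form an
open neighborhood $U$ of $\phi$ in $\Hom(\G,\hG)$. The members of $U\cap\Hom(\G,G)$ are
nondegenerate. They lie in finitely many $G$-conjugacy classes, by Theorem~\ref{finiteness} if
$\G$ is one-ended and by (H1) if $\G$ is finite. By Theorem~\ref{density}, $\phi$ is in the closure
of one of these classes. By Section~\ref{completions}, this closure is a $\hG$-conjugacy class.
\end{proof}

\section{Isomorphisms of profinite Coxeter groups}\label{isomorphisms}

\subsection{The one-ended case}
We prove Theorem~A in a more general form:

\begin{theorem}\label{main}
Let $\G$ be a one-ended special hyperbolic group of Coxeter type.
\begin{enumerate}
\item Let $G$ be a Coxeter group or a special hyperbolic group. Every isomorphism
$\Phi\co\hGa\to\hG$ is, up to an inner automorphism of $\hG$, induced by an isomorphism
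$\G\to G$.
\item The group $\Out(\G)$ is finite, and the natural map $\Out(\G)\to\Out(\hGa)$ is an
isomorphism.
\end{enumerate}
\end{theorem}

The case of a Coxeter group $G$ is reduced to the other one by the following lemma.

\begin{lemma}\label{hyperbolic}
A Coxeter group which embeds in the completion of a special hyperbolic group $\G$ is hyperbolic.
\end{lemma}

\begin{proof}
By Moussong's theorem (cf.\ Chapter~12 in \cite{Da}), a Coxeter group which is not hyperbolic has
a standard parabolic subgroup which is either irreducible affine of rank at least $3$, or a
direct product of two infinite Coxeter groups. In both cases, this subgroup is a one-ended
Coxeter group which contains $\Z^2$. By Theorem~\ref{conjugateinto}, it would embed in the
hyperbolic group $\G$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(1): By Lemma~\ref{hyperbolic}, $G$ is special hyperbolic in both cases. The restriction of $\Phi$
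to $\G$ is injective. By Theorem~\ref{conjugateinto}, after composing $\Phi$ with an inner
automorphism, we have $\Phi(\G)\subseteq G$. The resulting homomorphism $u\co\G\to G$ satisfies
$\hat u=\Phi$, so it is an isomorphism by Proposition~\ref{pairs}.
\smallskip

\noindent
(2): Automorphisms of $\G$ are nondegenerate, so $\Out(\G)$ is finite by
Theorem~\ref{finiteness}. The map $\Out(\G)\to\Out(\hGa)$ is surjective by the first item. If an
automorphism of $\G$ is induced by conjugation by an element of $\hGa$, then Lemma~\ref{tuples},
applied to the generators, shows that it is inner. Hence the map is also injective.
\end{proof}

\begin{remark}
It would not be enough to assume that $\G$ is generated by elements of finite order. This is
shown by the groups $\Delta=\langle x,y,z\mid x^p,y^q,z^r,xyz\rangle$ of the introduction, whose
last relator is not supported on a finite subgroup.
\end{remark}

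\subsection{Groups with more than one end}
For arbitrary hyperbolic Coxeter groups, we have:

\begin{theorem}\label{genus}
Let $W$ be a hyperbolic Coxeter group. Up to isomorphism, there are only finitely many Coxeter
groups $W'$ with $\widehat{W'}\cong\hW$, and all of them are hyperbolic.
\end{theorem}

\begin{proof}
Let $S$ and $S'$ be Coxeter generating sets of $W$ and $W'$, and identify the two completions. By
Lemma~\ref{hyperbolic}, $W'$ is hyperbolic. A subset $T\subseteq S$ is \emph{spherical} if the
subgroup $W_T$ which it generates is finite. We recall two standard properties of the action on
the Davis complex (cf.\ \cite{Da}). First, every finite subgroup of $W$ is conjugate into $W_T$ for
some maximal spherical $T$. Second, for such a $T$, the only fixed point of $W_T$ is the center
of the corresponding cell. Hence $W_T$ is conjugate into $W_U$, with $U$ spherical, only if $U=T$.
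The same holds in $W'$.

Let $T'\subseteq S'$ be maximal spherical. By Theorem~\ref{conjugateinto}, applied to $W$ and then
to $W'$, there are maximal spherical subsets $T\subseteq S$ and $U'\subseteq S'$ such that, in
$\hW$, the group $W'_{T'}$ is conjugate into $W_T$ and $W_T$ is conjugate into $W'_{U'}$. By
Lemma~\ref{tuples}, $W'_{T'}$ is then conjugate into $W'_{U'}$ in $W'$, so $U'=T'$. Comparing orders,
we see that $W'_{T'}$ is conjugate to $W_T$ in $\hW$. By Lemma~\ref{tuples} again, distinct
subsets $T'$ give distinct subsets $T$.

Therefore the number of maximal spherical subsets of $S'$, and the orders of the groups which
they generate, are bounded in terms of $(W,S)$. Every spherical subset of $S'$ lies in a maximal
one, and $|T'|\leq|W'_{T'}|$. This bounds both $|S'|$ and the finite entries of the Coxeter matrix
of $(W',S')$, which leaves finitely many possibilities.
\end{proof}

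\end{document}
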